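\documentclass[12pt]{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Ga}{{\mathbb G}_a}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\Rat}{{\rm Rat}}
\newcommand{\M}{{\rm M}}
\newcommand{\SL}{{\rm SL}(2,{\mathbb C})}

\begin{document}

\baselineskip=15.5pt

\title[Automorphisms of moduli of rational maps]{Automorphisms of the
moduli spaces of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{37P45, 14R20, 14J50, 32M17}

\keywords{Rational map, moduli space, vector field, automorphism,
infinite transitivity}


\begin{abstract}
Let $\M_d$ be the moduli space of rational self-maps of degree $d$ of the Riemann
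sphere, taken up to conjugacy. We show that the analogue for $\M_d$ of Royden's
rigidity theorem is false for every $d\geq 4$: the group of holomorphic
automorphisms of the orbifold $\M_d$ is infinite dimensional. When $d\geq 4$ is even,
the algebraic automorphisms already have a Zariski open orbit. The complement of this
orbit has codimension at least two, and the action on it is $m$-transitive for all $m$.
\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $d\geq 2$. Let $\Rat_d$ be the space of holomorphic maps
$f:\PP^1\longrightarrow\PP^1$ of degree $d$. It is a smooth affine variety of
dimension $2d+1$, on which $G:={\rm PGL}(2,\C)$ acts by conjugation with finite
stabilizers. There is a geometric quotient
$$
\pi\,:\,\Rat_d\,\longrightarrow\,\M_d\,:=\,{\rm Spec}\,\C[\Rat_d]^G\, ,\qquad
f\,\longmapsto\,[f]\, ,
$$
of dimension $2d-2$ \cite{Si2}. In complex dynamics $\M_d$ plays the part of the moduli
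space of Riemann surfaces.

A theorem of Royden implies that the moduli orbifold of compact Riemann surfaces of
genus at least three has no nontrivial holomorphic automorphism \cite{Ro}. This paper
is about the question whether $\M_d$ is rigid in the same way. Milnor showed that
$\M_2\cong\C^2$ \cite{Mi}, so the question for the underlying variety begins at $d=3$.
In higher degree it is known that $\M_d$ is rational \cite{Le}, and its singular locus
and divisor class group are described in \cite{MSW}. We know of no earlier example of
a nontrivial automorphism of $\M_d$ with $d\geq 3$.

Call an automorphism of $\M_d$ \emph{liftable} if it is induced by a $G$-equivariant
automorphism of $\Rat_d$. Liftable automorphisms respect the orbifold structure. Let
$$
{\mathcal S}_d\,\subset\,{\rm Aut}(\M_d)
$$
be the group of liftable algebraic automorphisms generated by all algebraic actions of
the additive group $\Ga$ on $\Rat_d$ that commute with $G$.

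The main result is the following (see Theorem \ref{thm1} and Corollary \ref{cor1}):

\begin{theorem}\label{thm-i1}
Let $d\geq 4$ be even. Then ${\mathcal S}_d$ has a Zariski open orbit
$O\subset\M_d$, whose complement has codimension at least two. For every $m\geq 1$, the
group ${\mathcal S}_d$ is transitive on ordered $m$-tuples of distinct points of $O$.
\end{theorem}

So in even degree the variety $\M_d$ cannot tell one general rational map from another.
For instance, its algebraic automorphisms do not preserve hyperbolicity
(Corollary \ref{cor2}).

Holomorphic rigidity fails in odd degrees as well (see Theorem \ref{thm2}):

\begin{theorem}\label{thm-i2}
For every $d\geq 4$, the group of liftable holomorphic automorphisms of $\M_d$ is
infinite dimensional.
\end{theorem}

The closest earlier result that we know is due to Reichstein, who proved multiple
transitivity for automorphisms of the space of conjugacy classes of sufficiently long
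tuples of matrices \cite{Re}. There the group acts on a vector space, and equivariant
shears are at hand. Here the resultant has to stay nonzero, and the main task is to
find enough equivariant additive flows. Once they are found, a theorem of
\cite{AFKKZ} converts an open orbit into multiple transitivity.

We do not determine the whole group ${\rm Aut}(\M_d)$, and we prove nothing for $d=3$.
For odd $d\geq 5$ we do not know whether nontrivial \emph{algebraic} automorphisms
exist. Proposition \ref{prop-odd} shows that one of the two kinds of flows used for
Theorem \ref{thm-i1} is absent in odd degree.

\section{Invariant open subsets and equivariant maps}

From now on $d\geq 4$. Let $V$ be the vector space of pairs $F=(P,Q)$ of binary forms of
degree $d$, viewed as maps $\C^2\longrightarrow\C^2$. Then $\Rat_d$ is the complement in
$\PP(V)$ of the zero locus of the resultant ${\rm Res}$, which is homogeneous of
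degree $2d$. The conjugation action is the restriction to the diagonal of the action
$$
(g,k)\cdot f\,=\,g\circ f\circ k^{-1}
$$
of $G\times G$ on $\Rat_d$. An action of $G$ alone on $\Rat_d$ always means conjugation.

\begin{lemma}\label{lem1}
Let $\Gamma$ be either $G$ or $G\times G$. Every $\Gamma$-stable closed subset
$D\subset\Rat_d$ of pure codimension one is the zero set of a $\Gamma$-invariant regular
function. In particular, every nonempty $\Gamma$-stable affine open subset of $\Rat_d$
has the form $\{h\neq 0\}$ with $h\in\C[\Rat_d]^\Gamma$.
\end{lemma}

\begin{proof}
Let $R$ be a reduced homogeneous equation, of degree $e$, for the closure of $D$ in
$\PP(V)$. The group $\SL$, respectively $\SL\times\SL$, preserves the lines spanned by
$R$ and by ${\rm Res}$. It has no nontrivial characters, so it fixes both polynomials.
Hence $R^{2d}/{\rm Res}^e$ is the required function. The second statement follows
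because the complement of a nonempty affine open subset is empty or of pure codimension
one.
\end{proof}

Algebraic $\Ga$-actions on an affine variety correspond to vector fields that are
locally nilpotent as derivations of the coordinate ring. The next lemma is an
equivariant form of the usual passage from cylinders to $\Ga$-actions; compare
\cite{KPZ}.

\begin{lemma}\label{lem2}
Let $\Omega\subset\Rat_d$ be a nonempty $G$-stable affine open subset, and let
$\partial$ be a $G$-invariant locally nilpotent vector field on $\Omega$. Then there is a
$G$-invariant locally nilpotent vector field on $\Rat_d$ whose restriction to $\Omega$
is the product of $\partial$ with a nowhere vanishing function.
\end{lemma}

\begin{proof}
Write $\Omega=\{h\neq 0\}$ as in Lemma \ref{lem1}. A nowhere vanishing polynomial in one
variable is constant, so $h$ is constant on the orbits of $\partial$. Thus
$\partial h=0$. For large $N$, the derivation $h^N\partial$ sends a finite set of
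generators of $\C[\Rat_d]$ into $\C[\Rat_d]$, and hence it preserves this ring. It is
$G$-invariant, and it is locally nilpotent because
$(h^N\partial)^j=h^{Nj}\partial^j$.
\end{proof}

\begin{lemma}\label{lem3}
A general point of $\Rat_d$ has trivial stabilizer in $G\times G$.
\end{lemma}

\begin{proof}
A general set of $2d-2$ points of $\PP^1$ is the critical set of a rational map of degree
$d$ \cite{Go}. As $\Rat_d$ is irreducible, the critical set of a general $f$ is therefore
a general set of $2d-2\geq 6$ points. No nontrivial element of $G$ preserves such a set.
If $g\circ f\circ k^{-1}=f$, then $k$ preserves the critical set of $f$, so $k=1$. Since
$f$ is surjective, we also get $g=1$.
\end{proof}

We will use two standard facts. Suppose that a linear algebraic group $\Gamma$ acts on an
irreducible complex variety $X$, and that a general point has trivial stabilizer. First,
there is a $\Gamma$-stable dense open subset $U\subset X$ which is a principal
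$\Gamma$-bundle over a variety $U/\Gamma$ \cite[Theorem 4.7]{BF}. Second, a
representation $E$ of $\Gamma$ defines a vector bundle on $U/\Gamma$, and this bundle
becomes trivial after shrinking $U$. Consequently, after shrinking $U$, there are
$\Gamma$-equivariant morphisms
\begin{equation}\label{nn}
\ell_1,\cdots,\ell_n\,:\,U\,\longrightarrow\,E\, ,\qquad n=\dim E\, ,
\end{equation}
whose values at each point form a basis of $E$. This is the ``no-name lemma''
(see \cite{BK}).

By a \emph{covariant point} we mean a rational map $c:\Rat_d\dashrightarrow\PP^1$ such
that
\begin{equation}\label{cov}
c(g\circ f\circ k^{-1})\,=\,g(c(f))\qquad\text{for all }\ g,k\in G\, .
\end{equation}

\begin{proposition}\label{prop1}
If $d$ is even, there are infinitely many distinct covariant points.
\end{proposition}

\begin{proof}
Let ${\rm GL}(2,\C)\times\SL$ act on $V$ by $(g,k)\cdot F=g\circ F\circ k^{-1}$. Since $d$
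is even, $(1,-1)$ acts trivially. So we obtain an action of
$\Gamma:={\rm GL}(2,\C)\times G$. By Lemma \ref{lem3}, an element of $\Gamma$ fixing a
general $F$ has the form $(g,1)$ with $g$ a scalar, and this scalar must be $1$.

Apply \eqref{nn} to the standard representation $E=\C^2$ of the first factor of $\Gamma$.
For $s\in\C$, the map $[\ell_1+s\ell_2]:V\dashrightarrow\PP^1$ is invariant under scalars.
It therefore descends to $\Rat_d$, where it satisfies \eqref{cov}. Different values of $s$
give different maps, because $\ell_1$ and $\ell_2$ are pointwise linearly independent.
\end{proof}

\section{Continued fractions}

For $f\in\Rat_d$ we have
$$
T_f\Rat_d\,=\,H^0(\PP^1,\,f^*T\PP^1)\, ,
$$
and $f^*T\PP^1$ is a line bundle of degree $2d$. For $p\in\PP^1$, let
$$
L_p(f)\,\subset\,T_f\Rat_d
$$
be the line of sections vanishing to order $2d$ at $p$. The differential of the action of
$(g,k)$ carries $L_p(f)$ to $L_{k(p)}(g\circ f\circ k^{-1})$. In terms of binary forms,
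$L_p(f)$ is spanned by the $2d$-th power of a linear form vanishing at $p$. So the
Vandermonde determinant gives
\begin{equation}\label{van}
T_f\Rat_d\,=\,\bigoplus_{j=0}^{2d}L_{p_j}(f)
\end{equation}
for any distinct points $p_0,\cdots,p_{2d}$. In this section we write down affine lines
in $\Rat_d$ which are tangent to $L_\infty$.

Let
$$
Z\,:=\,(\C^*)^{d-1}\times\C^{d-3}\, ,
$$
with coordinates $w=(b_1,\cdots,b_{d-1};\,a_3,\cdots,a_{d-1})$. Its dimension is $2d-4$.
Put $a_0=a_1=0$ and $a_2=1$. Define polynomials in $z$ by $q_d=1$,
$q_{d-1}=z+a_{d-1}$ and
\begin{equation}\label{rec}
q_i\,=\,(z+a_i)\,q_{i+1}+b_{i+1}\,q_{i+2}\, ,\qquad 0\leq i\leq d-2\, .
\end{equation}
Then $q_i$ is monic of degree $d-i$. Consecutive polynomials are coprime, because the
$b_i$ are nonzero. Hence we get a morphism $Z\longrightarrow\Rat_d$,
$w\longmapsto\varphi_w$, where
\begin{equation}\label{cf}
\varphi_w(z)\,:=\,\frac{q_0}{q_1}\,=\,
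z+\cfrac{b_1}{z+a_1+\cfrac{b_2}{z+a_2+\cdots+\cfrac{b_{d-1}}{z+a_{d-1}}}}\ .
\end{equation}
Since $d\geq 4$, the coefficient
$$
t\,:=\,a_{d-1}
$$
is one of the coordinates of $Z$. Let $B\subset G$ be the stabilizer of $\infty$, that
is, the group of affine maps of $\C$.

\begin{lemma}\label{lem4}
If $g\circ\varphi_w\circ A=\varphi_{w'}$, with $g\in G$, $A\in B$ and $w,w'\in Z$, then
$g=A=1$ and $w=w'$.

For every $w\in Z$, the tangent vector $\partial\varphi_w/\partial t$ is a nonzero element
of $L_\infty(\varphi_w)$.
\end{lemma}

\begin{proof}
Both $\varphi_w$ and $\varphi_{w'}$ are of the form $z+O(1/z)$ near $\infty$. It follows
that $g$ fixes $\infty$, and then that $g=A^{-1}$. Write $A(z)=sz+r$. The map
$A^{-1}\circ\varphi_w\circ A$ is the continued fraction \eqref{cf} with $a_i$ replaced by
$(a_i+r)/s$ and $b_i$ replaced by $b_i/s^2$, for $1\leq i\leq d-1$. By the Euclidean
algorithm, the coefficients of such a continued fraction are determined by the rational
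function. Comparing $a_1$ and $a_2$ we find $r/s=0$ and $(1+r)/s=1$. So $A=1$, and hence
$g=1$ and $w=w'$.

For the second statement, denote $\partial/\partial t$ by a dot, and put
$D_i:=q_{i+1}\dot q_i-q_i\dot q_{i+1}$. Then $D_{d-1}=1$, while \eqref{rec} gives
$D_i=-b_{i+1}D_{i+1}$ for $0\leq i\leq d-2$. Therefore
$$
D_0\,=\,(-1)^{d-1}b_1\cdots b_{d-1}\, ,
$$
which is nonzero and independent of $z$. We have $\varphi_w(\infty)=\infty$. In the
coordinate $1/z$ on the target, the tangent vector in question is
$$
\frac{\partial}{\partial t}\Big(\frac{q_1}{q_0}\Big)\,=\,-\frac{D_0}{q_0^2}\, .
$$
This vanishes to order exactly $2d$ at $\infty$.
\end{proof}

\section{Vector fields on the space of rational maps}

Let ${\mathfrak g}=H^0(\PP^1,T\PP^1)$ be the Lie algebra of $G$. For $f\in\Rat_d$ put
$$
{\mathfrak g}(f)\,:=\,\{\xi\circ f\,\mid\,\xi\in{\mathfrak g}\}\,\subset\,T_f\Rat_d\, .
$$
For $p\in\PP^1$, let $N_p(f)\subset{\mathfrak g}(f)$ be the line given by the vector
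fields $\xi$ having a double zero at $p$. For any three distinct points,
\begin{equation}\label{van2}
{\mathfrak g}(f)\,=\,N_{p_0}(f)\oplus N_{p_1}(f)\oplus N_{p_2}(f)\, .
\end{equation}

The lines of the previous section depend on the choice of a point of $\PP^1$. We will
make that choice with a covariant point $c$. As $f$ moves along a line, $c(f)$ moves too,
and we bring it back by composing $f$ with a M\"obius transformation. This can be done
polynomially, because a general line misses the indeterminacy locus of $c$. The idea of
letting an additive flow avoid a subset of codimension two goes back to Gromov \cite{Gr}
and Winkelmann \cite{Wi}.

\begin{proposition}\label{prop2}
Let $c$ be a covariant point. There are $G$-invariant locally nilpotent vector fields
$\eta$ and $\theta$ on $\Rat_d$, and a dense open subset $\Omega\subset\Rat_d$ on which $c$
is defined, such that for every $f\in\Omega$:
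\begin{enumerate}
\item $\eta(f)$ is a nonzero element of $N_{c(f)}(f)$, and

\item $\theta(f)$ is the sum of a nonzero element of $L_{c(f)}(f)$ and an element of
${\mathfrak g}(f)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $c=[u:v]$, where $u$ and $v$ are coprime homogeneous polynomials on $V$ of the same
degree. The indeterminacy locus of $c$ is
$$
Y\,:=\,\{u=v=0\}\,\subset\,\Rat_d\, .
$$
It has dimension at most $2d-1$. By \eqref{cov} it is stable under $G\times G$.

Let $Y_Z:=\{w\in Z\,\mid\,\varphi_w\in Y\}$. The morphism
$$
G\times B\times Z\,\longrightarrow\,\Rat_d\, ,\qquad
(g,A,w)\,\longmapsto\,g\circ\varphi_w\circ A\, ,
$$
is injective by Lemma \ref{lem4}, and it sends $G\times B\times Y_Z$ into $Y$. Hence
$$
\dim Y_Z\,\leq\,(2d-1)-5\,=\,2d-6\, .
$$
Write $Z=Z_0\times\C$, where the second factor has the coordinate $t$. Since
$\dim Z_0=2d-5$, the projection of $Y_Z$ to $Z_0$ is not dense. So there is a nonempty
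affine open subset $Z_1\subset Z_0$ such that
$$
W\,:=\,Z_1\times\C
$$
is disjoint from $Y_Z$.

Let $F_w\in V$ be the homogenization of $(q_0,q_1)$ in degree $d$. The regular functions
$u(F_w)$ and $v(F_w)$ have no common zero on the affine variety $W$. So there are
$\alpha,\beta\in\C[W]$ with $\alpha\,u(F_w)+\beta\,v(F_w)=1$. Define a morphism
$$
\gamma\,:\,W\,\longrightarrow\,\SL\, ,\qquad
\gamma(w)\,=\,\begin{pmatrix}\alpha(w)&\beta(w)\\ -v(F_w)&u(F_w)\end{pmatrix}.
$$
The M\"obius transformation $\gamma(w)$ sends $c(\varphi_w)$ to $[1:0]=\infty$.

Now consider the morphism
\begin{equation}\label{psi}
\Psi\,:\,G\times B\times W\,\longrightarrow\,\Rat_d\, ,\qquad
(k,b,w)\,\longmapsto\,k\circ b\circ\gamma(w)\circ\varphi_w\circ k^{-1}\, .
\end{equation}
Its image is disjoint from $Y$, and \eqref{cov} gives
\begin{equation}\label{ck}
c(\Psi(k,b,w))\,=\,k(\infty)\, .
\end{equation}

We claim that $\Psi$ is injective. Suppose that $\Psi(k,b,w)=\Psi(k',b',w')$. By
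\eqref{ck}, the element $A:=k^{-1}k'$ lies in $B$. Moreover,
$$
b'\circ\gamma(w')\circ\varphi_{w'}\,=\,
A^{-1}\circ b\circ\gamma(w)\circ\varphi_w\circ A\, .
$$
Lemma \ref{lem4} yields $A=1$ and $w=w'$. Then $b=b'$ as well, which proves the claim.

The source and the target of $\Psi$ are smooth irreducible varieties of dimension $2d+1$.
So $\Psi$ is birational and injective, and by Zariski's main theorem it is an open
embedding. Let $\Omega$ be its image. It is affine, because $G$, $B$ and $W$ are affine.
It is $G$-stable, and $\Psi$ identifies the conjugation action on $\Omega$ with left
multiplication on the factor $G$.

Let $\tau_s\in B$ be the translation $z\longmapsto z+s$. The two $\Ga$-actions
$$
b\,\longmapsto\,\tau_s\circ b\qquad\text{and}\qquad t\,\longmapsto\,t+s
$$
on $G\times B\times W$ commute with $G$. They define $G$-invariant locally nilpotent
vector fields $\eta_0$ and $\theta_0$ on $\Omega$.

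Take $f=\Psi(k,b,w)$. The first action sends $f$ to $(k\tau_sk^{-1})\circ f$. So
$\eta_0(f)$ is a nonzero element of $N_{k(\infty)}(f)$. The variable $t$ enters
\eqref{psi} through $\gamma(w)$ and through $\varphi_w$, so $\theta_0(f)$ is a sum of two
terms. The term obtained by differentiating $\gamma(w)$ lies in ${\mathfrak g}(f)$. By
Lemma \ref{lem4}, the term obtained by differentiating $\varphi_w$ is a nonzero element
of $L_{k(\infty)}(f)$. In view of \eqref{ck}, the fields $\eta_0$ and $\theta_0$ satisfy
(1) and (2).

Both conditions survive multiplication by a nowhere vanishing function. So
Lemma \ref{lem2} provides $\eta$ and $\theta$.
\end{proof}

\begin{corollary}\label{cor-span}
Let $d$ be even. There are finitely many $G$-invariant locally nilpotent vector fields on
$\Rat_d$ which span the tangent space at a general point.
\end{corollary}

\begin{proof}
Using Proposition \ref{prop1}, choose distinct covariant points $c_0,\cdots,c_{2d}$. Let
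$\eta_j$, $\theta_j$ and $\Omega_j$ be given by Proposition \ref{prop2} for $c_j$. A
general $f$ lies in every $\Omega_j$, and the points $p_j:=c_j(f)$ are distinct. By
\eqref{van2}, the vectors $\eta_j(f)$ span ${\mathfrak g}(f)$. Hence the span of all the
$\eta_j(f)$ and $\theta_j(f)$ contains each line $L_{p_j}(f)$. By \eqref{van} it is the
whole tangent space.
\end{proof}

\section{The transitivity theorem}

We first state the result needed from \cite{AFKKZ}. Let $X$ be an irreducible affine
variety of dimension at least two. Let ${\mathcal N}$ be a set of locally nilpotent
vector fields on $X$, and let ${\mathcal S}$ be the group generated by their flows. The
set ${\mathcal N}$ is called \emph{saturated} if
\begin{itemize}
\item it is stable under conjugation by ${\mathcal S}$, and

\item $e\partial\in{\mathcal N}$ whenever $\partial\in{\mathcal N}$, $e\in\C[X]$ and
$\partial e=0$.
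\end{itemize}
If ${\mathcal N}$ is saturated and ${\mathcal S}$ has a Zariski open orbit, then
${\mathcal S}$ is $m$-transitive on that orbit for every $m$
\cite[Theorem 2.2]{AFKKZ}.

\begin{theorem}\label{thm1}
Let $d\geq 4$ be even. The group ${\mathcal S}_d$ has a Zariski open orbit
$O\subset\M_d$, and it is $m$-transitive on $O$ for every $m\geq 1$.
\end{theorem}

\begin{proof}
Let $\partial_1,\cdots,\partial_n$ be the vector fields in Corollary \ref{cor-span}, and
let $f$ be a point at which they span the tangent space. The morphism
$$
\C^n\,\longrightarrow\,\Rat_d\, ,\qquad (s_1,\cdots,s_n)\,\longmapsto\,
\exp(s_1\partial_1)\circ\cdots\circ\exp(s_n\partial_n)(f)\, ,
$$
is a submersion at the origin. Its composition with $\pi$ is therefore dominant. So the
orbit $O:={\mathcal S}_d\cdot[f]$ contains a nonempty Zariski open subset of $\M_d$. Being
the union of the translates of that subset, $O$ is Zariski open.

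Let ${\mathcal N}$ consist of the restrictions to $\C[\M_d]=\C[\Rat_d]^G$ of all
$G$-invariant locally nilpotent derivations of $\C[\Rat_d]$. Their flows generate
${\mathcal S}_d$. Every element of ${\mathcal S}_d$ lifts to a $G$-equivariant algebraic
automorphism of $\Rat_d$, so ${\mathcal N}$ is stable under conjugation by
${\mathcal S}_d$. If $\partial$ is $G$-invariant and locally nilpotent, and $e$ is a
$G$-invariant function with $\partial e=0$, then $e\partial$ is again $G$-invariant and
locally nilpotent. Thus ${\mathcal N}$ is saturated, and the theorem quoted above
applies.
\end{proof}

\begin{corollary}\label{cor1}
The complement of $O$ in $\M_d$ has codimension at least two.
\end{corollary}

\begin{proof}
Let $D$ be the union of the codimension one components of
$\Rat_d\setminus\pi^{-1}(O)$, and suppose that it is nonempty. By Lemma \ref{lem1}, it is
the zero set of some $h\in\C[\M_d]$. A $\Ga$-action on $\Rat_d$ commuting with $G$
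preserves $\pi^{-1}(O)$, so it preserves $D$. Along an orbit outside $D$, the function $h$
is a nowhere vanishing polynomial, hence a constant. Therefore $h$ is
${\mathcal S}_d$-invariant. As $O$ is dense, $h$ is constant, which is a contradiction.
So $D$ is empty. The corollary follows because all fibers of $\pi$ have dimension three.
\end{proof}

\begin{corollary}\label{cor2}
Let $d\geq 4$ be even. Some element of ${\mathcal S}_d$ sends the class of a hyperbolic
map to the class of a map with a parabolic fixed point.
\end{corollary}

\begin{proof}
The hyperbolic classes form a nonempty open subset of $\M_d$ in the Euclidean topology, so
one of them lies in $O$. The maps having a multiple fixed point are defined by the
vanishing of a discriminant, and $z+z^{1-d}$ is one of them. Their classes form a
hypersurface in $\M_d$, which meets $O$ by Corollary \ref{cor1}.
\end{proof}

\section{Holomorphic automorphisms and odd degrees}

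In this section $d\geq 4$ may have either parity. By Lemma \ref{lem3}, there is a
$(G\times G)$-stable dense open subset $U\subset\Rat_d$ which is a principal
$(G\times G)$-bundle
$$
U\,\longrightarrow\,S\, .
$$
We shrink $S$ so that it is smooth and affine, and so that \eqref{nn} holds for
$E={\mathfrak g}$, on which $(g,k)$ acts as ${\rm Ad}(g)$. Then $U$ is affine, and
$\dim S=2d-5>0$. Since the action on $U$ is free, for $f\in U$ and $g,g'\in G$ we have
\begin{equation}\label{fr}
[g\circ f]\,=\,[g'\circ f]\qquad\text{if and only if}\qquad g\,=\,g'\, .
\end{equation}

\begin{theorem}\label{thm2}
Take points $f_1,\cdots,f_m\in U$ with distinct images in $S$, and take any
$g_1,\cdots,g_m\in G$. There is a holomorphic one-parameter group $\{\Phi_s\}_{s\in\C}$
of $G$-equivariant biholomorphisms of $\Rat_d$ such that
$$
\Phi_1(f_i)\,=\,g_i\circ f_i\, ,\qquad 1\leq i\leq m\, .
$$
Consequently, the group of liftable holomorphic automorphisms of $\M_d$ is infinite
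dimensional.
\end{theorem}

\begin{proof}
The exponential map of $G$ is surjective, so we can write $g_i=\exp(\xi_i)$. Regular
functions on $S$ take arbitrary values on a finite set. So a linear combination of the
maps \eqref{nn}, with coefficients in $\C[S]$, gives an equivariant morphism
$\nu_0:U\longrightarrow{\mathfrak g}$ with $\nu_0(f_i)=\xi_i$ for all $i$.

Write $U=\{h\neq 0\}$, where $h$ is $(G\times G)$-invariant (Lemma \ref{lem1}). Choose $N$
such that $h^N\nu_0$ is regular on $\Rat_d$. Choose a polynomial $\rho(x)$, divisible by
$x^N$, which takes the value $1$ at each of the nonzero numbers $h(f_i)$. Then
$\nu:=\rho(h)\,\nu_0$ is regular on $\Rat_d$, we have $\nu(f_i)=\xi_i$, and
\begin{equation}\label{nu}
\nu(g\circ f\circ k^{-1})\,=\,{\rm Ad}(g)\,\nu(f)\, .
\end{equation}
Define
$$
\Phi_s(f)\,:=\,\exp(s\,\nu(f))\circ f\, .
$$
From \eqref{nu} we get $\nu(\Phi_s(f))=\nu(f)$, and hence
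$\Phi_s\circ\Phi_{s'}=\Phi_{s+s'}$. From \eqref{nu} we also get
$\Phi_s(k\circ f\circ k^{-1})=k\circ\Phi_s(f)\circ k^{-1}$. This proves the first
statement.

Locally in the Euclidean topology, $\M_d$ is the quotient of a slice transverse to a
$G$-orbit by a finite stabilizer. So each $\Phi_s$ descends to a biholomorphism of $\M_d$.
By \eqref{fr}, the orbit of $([f_1],\cdots,[f_m])\in(\M_d)^m$ under the liftable
automorphisms contains an injective holomorphic image of $G^m$. Since $S$ is infinite,
$m$ can be arbitrarily large.
\end{proof}

Call the image in $\M_d$ of an orbit of $G\times G$ a \emph{two-sided class}. The flows
$\Phi_s$ preserve every two-sided class. Whether an algebraic flow can do the same depends
on the parity of $d$. The obstruction is the sign which also governs Silverman's
comparison of fields of moduli with fields of definition \cite{Si1}.

\begin{proposition}\label{prop-odd}
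There is a nontrivial algebraic action of $\Ga$ or $\Gm$ on $\M_d$ preserving the
two-sided class of a general point if and only if $d$ is even.
\end{proposition}

\begin{proof}
Let $d$ be even. The flow of the vector field $\eta$ constructed in
Proposition \ref{prop2} composes a general $f$ with nontrivial M\"obius transformations.
By \eqref{fr} it acts nontrivially on $\M_d$.

Conversely, let $H\in\{\Ga,\Gm\}$ act as in the statement. After shrinking $S$, we may
assume that $H$ preserves every fiber of the smooth morphism $\pi(U)\longrightarrow S$.
The morphism
$$
G\times U\,\longrightarrow\,U\times_S\pi(U)\, ,\qquad
(g,f)\,\longmapsto\,(f,\,[g\circ f])\, ,
$$
is surjective because $[g\circ f\circ k^{-1}]=[k^{-1}g\circ f]$, and it is injective by
\eqref{fr}. Both varieties are smooth, so it is an isomorphism. Hence there is a unique
morphism $\sigma:H\times U\longrightarrow G$ such that
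$s\cdot[f]=[\sigma(s,f)\circ f]$. By uniqueness,
\begin{equation}\label{sig}
\sigma(s,\,k\circ f\circ k^{-1})\,=\,k\,\sigma(s,f)\,k^{-1}\, .
\end{equation}

Let $K$ be the function field of $\Rat_d$. Embed $G$ in $\PP^3$ as the complement of the
quadric of singular matrices. Since the action is nontrivial, $\sigma$ defines a
nonconstant morphism $H_K\longrightarrow G_K$. Its extension to $\PP^1_K$ must meet the
quadric, and it can do so only at $s=0$ or $s=\infty$. The value at such a point is a
matrix of rank one over $K$, up to scalars. The image of this matrix defines a rational
map $c:\Rat_d\dashrightarrow\PP^1$. By \eqref{sig}, it satisfies
$c(k\circ f\circ k^{-1})=k(c(f))$.

Represent $c$ by a pair $\ell=(u,v)$ of coprime homogeneous polynomials on $V$. Such a
pair is unique up to a constant factor, and $\SL$ has no nontrivial characters. Therefore
$$
\ell(k\circ F\circ k^{-1})\,=\,k\,\ell(F)\qquad\text{for all }\ k\in\SL\, .
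$$
Taking $k=-1$ gives $\ell((-1)^{d+1}F)=-\ell(F)$. Since $\ell\neq 0$, the degree $d$ is
even.
\end{proof}

\end{document}
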